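\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\R}{\mathfrak{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\al}{\mathfrak{a}}
\newcommand{\dl}{\mathfrak{d}}
\newcommand{\SLm}{\mathrm{SL}(m,\C)}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hp}{H^1_{\mathrm{par}}}
\newcommand{\Zp}{Z^1_{\mathrm{par}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{commnt}[theorem]{Comment}
\newtheorem{definition}[theorem]{Definition}

\title[Dense Orbits in Symplectic Leaves]{Density of Mapping Class Group Orbits in the Symplectic Leaves of $\SLm$-Character Varieties}
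\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14M35; Secondary 57K20, 53D30}

\begin{document}

\begin{abstract}
The mapping class group of a compact surface acts on the $\SLm$-character variety by Poisson automorphisms. We show, for every rank $m$ and every genus at least four, that the orbit of a Zariski dense representation is Zariski dense in its symplectic leaf, unless some non-separating simple closed curve has two eigenvalues whose ratio is a root of unity. This covers every Zariski dense Borel Anosov representation. The same holds for the diagonal action on inequivalent representations, and for unitary representations the orbit is dense in the usual topology. As an application, we determine the equivariant dominant rational maps between leaves.
\end{abstract}

\maketitle

\section{Introduction}

The character variety of a compact oriented surface is a Poisson variety, and its symplectic leaves are obtained by fixing the conjugacy classes at the boundary. The mapping class group preserves the bracket and the boundary classes. So an orbit can at best fill out a leaf. An orbit is smaller when the image of the representation lies in a proper algebraic subgroup. It is a basic problem to decide, for a given representation, whether there is any further constraint on its orbit (see \cite{G4, Lit}). Further constraints do occur: quantum representations give examples with infinite image and finite orbit \cite{KS}. We show that, from genus four on, a further constraint always forces a resonance among the eigenvalues of a simple closed curve.

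Here is some background. Goldman constructed the symplectic form, computed the bracket of trace functions, and identified the Hamiltonian flows of simple curves with twist flows \cite{G1,G2}. The form was extended to surfaces with boundary in \cite{GHJW}. Lawton \cite{L} extended the bracket formula to these surfaces, and worked out the bracket and its symmetries under outer automorphisms for $\mathrm{SL}(3,\C)$ in Euler characteristic $-1$.

For compact groups the mapping class group acts ergodically, by Goldman \cite{G3} and Pickrell--Xia \cite{PX1,PX2}. For complex groups the existence of Zariski dense orbits is studied in \cite{KPS, Ba}. These results concern almost every orbit, or a very general one, and do not say whether a given orbit is dense. Individual orbits are well understood in rank two, through the work of Previte--Xia \cite{PrX}, Biswas--Gupta--Mj--Whang \cite{BGMW}, and Salehi Golsefidy--Tamam \cite{GT}. In higher rank, Landesman and Litt \cite{LL} determined the finite orbits when $m<\sqrt{g+1}$. Orbit closures for automorphisms of free groups are described in \cite{CDM}, when the target is compact and the free group has large rank. In this paper the genus does not have to grow with $m$.

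Section \ref{leaves} sets up leaves and twist flows. In Section \ref{density} we reduce the main theorem to three propositions. The first, about eigenvectors on a pair of pants, is proved in Section \ref{pants}, and the other two in Section \ref{frames}. Section \ref{unitary} treats unitary representations, and Section \ref{apps} gives the applications.

To state the results, let $\Sigma$ be a compact, connected, oriented surface of genus $g\geq 4$, with or without boundary, and let $\pi=\pi_1(\Sigma)$. Call $\rho:\pi\to\SLm$ {\it nonresonant} if, for every non-separating simple closed curve $\gamma$, the eigenvalues $\lambda_1,...,\lambda_m$ of $\rho(\gamma)$ have no ratio $\lambda_a/\lambda_b$, $a\neq b$, equal to a root of unity.

\begin{theorem}\label{intro1}
Let $\rho:\pi\to\SLm$ be nonresonant with Zariski dense image. Then the Zariski closure of its mapping class group orbit contains the symplectic leaf through $\rho$.
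\end{theorem}

\begin{theorem}\label{intro2}
Let $\rho:\pi\to\SU(m)$ be nonresonant with dense image. Then its orbit is dense, in the usual topology, among the classes of irreducible $\SU(m)$-representations with the same boundary classes.
\end{theorem}

A Borel Anosov representation of a closed surface group sends each non-trivial element to a matrix whose eigenvalues have distinct moduli \cite{Lab,GW}. So every Zariski dense Borel Anosov representation has a Zariski dense orbit in the whole character variety. We prove Theorem \ref{intro1} for semisimple subgroups of products of special linear groups as well. It follows that any number of inequivalent representations as in Theorem \ref{intro1} move independently (Corollary \ref{tuples}). It also follows that the only equivariant dominant rational maps between leaves are given by duality and by tensoring with a character (Corollary \ref{maps}).

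Several ingredients are due to others. Passing from Dehn twists to twist flows is the method of \cite{G3,PX1,GX}. Wang \cite{W} applies it to the joint Zariski closure of a pair of Hitchin holonomies. Proposition \ref{span} was proved for Hitchin representations by Bridgeman, Canary and Labourie \cite[Proposition 10.1]{BCL}, who use the general position of eigenvectors that such representations enjoy. Here general position is deduced from invariance under the mapping class group (Proposition \ref{full}). The other new step assembles the multiplicative relations among the eigenvalues of different curves into a single flat endomorphism (Proposition \ref{maximal}).

\section{Leaves \& Twist Flows}\label{leaves}

\subsection{Definitions}
Throughout, $\Sigma=\Sigma_{n,g}$ has genus $g\geq 4$ and $n\geq 0$ boundary circles. Let $\Mod$ be the group of isotopy classes of orientation preserving homeomorphisms that preserve each boundary circle. The word {\it curve} means non-separating simple closed curve. We think of representations as local systems and move the base point as needed. A {\it generic} point is one outside a suitable meager set in the usual topology.

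Let $\G$ be a connected semisimple complex algebraic group with Lie algebra $\g$. Fix a faithful representation $V=V_1\oplus\cdots\oplus V_k$ with each $V_i$ irreducible. The main example is $\G=\SLm$ and $V=\C^m$. Put
$$R=\End(V_1)\oplus\cdots\oplus\End(V_k),\qquad \langle x,y\rangle=\tr(xy).$$
This form is non-degenerate on $R$ and on $\g\subset R$, so $\g$ is a direct summand of the $\G$-module $R$.

\begin{definition}
A representation $\sigma:\pi\to\G$ is nonresonant at a curve $\gamma$ if $\sigma(\gamma)^j$ has distinct eigenvalues on $V_i$, for each $i$ and each $j\geq 1$. It is nonresonant if this holds at every curve.
\end{definition}

Eigenvalues on different summands are not compared.

Let $\R=\mathrm{Hom}(\pi,\G)$ and $\X=\R/\!\!/\G$. Let $\R^s\subset\R$ consist of those $\sigma$ for which each $V_i$ is irreducible and $\Ad\,\sigma(\pi)$ spans the same subalgebra of $\End(\g)$ as $\Ad\,\G$. This set is Zariski open and contains all representations with Zariski dense image. For $\sigma\in\R^s$, every $\pi$-invariant subspace of $\g$ is an ideal, and $H^0(\pi,\g)=0$.

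Fix conjugacy classes $C_1,...,C_n$ in $\G$. We use the following standard facts \cite{G1,GHJW,L}. The $\sigma\in\R^s$ with these boundary classes form a smooth variety of dimension $(2g-1)\dim\G+\sum\dim C_j$. Its tangent space at $\sigma$ is the space $\Zp$ of cocycles $u:\pi\to\g$ that are coboundaries on each boundary circle, where $u$ corresponds to the variation $\dot\sigma(\gamma)=u(\gamma)\sigma(\gamma)$. The cup product and the form $\langle\ ,\ \rangle$ define a non-degenerate skew form $\omega$ on the quotient $\Hp$ of $\Zp$ by the coboundaries.

A {\it leaf} $\LL$ is a connected component of this smooth variety. Its image in $\X$ is a symplectic leaf, which we also call a leaf. A subset of $\R$ is {\it $\Gamma$-invariant}, for $\Gamma\subset\Mod$, if it is preserved by conjugation and by $\Gamma$.

\subsection{Twists}
Let $\gamma$ be a curve, and let $z\in\G$ commute with $\sigma(\gamma)$. Cut the local system along $\gamma$ and reglue it by $z$, to obtain a representation $\sigma_z$ with the same boundary classes. In algebraic terms, $\pi$ is an HNN extension of $\pi_1(\Sigma-\gamma)$, and one multiplies the image of the stable letter by $z$. Write $\g^\gamma$ for the fixed space of $\Ad\,\sigma(\gamma)$. For $t\in\g^\gamma$, let $\xi_\gamma(t)\in\Zp$ be the derivative of $\sigma_{\exp(st)}$ at $s=0$. We need three properties.
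\begin{enumerate}
\item[(T1)] Taking $z=\sigma(\gamma)^j$ gives the image of $\sigma$ under the $j$-th power of the Dehn twist about $\gamma$.
\item[(T2)] If a loop $\gamma'$ crosses $\gamma$ once, at the base point, then $\sigma_z(\gamma')$ is conjugate to $\sigma(\gamma')z^{\pm1}$.
\item[(T3)] $\omega(u,\xi_\gamma(t))=\pm\langle u(\gamma),t\rangle$ for all $u\in\Zp$.
\end{enumerate}
The first two are immediate. The third holds because $\xi_\gamma(t)$ is Poincar\'e dual to the cycle $\gamma\otimes t$; see \cite{G2}, and \cite[Section 4]{L} for this duality in the presence of boundary.

Suppose $\sigma$ is nonresonant at $\gamma$. Let $\dl_\gamma$ be the commutant of $\sigma(\gamma)$ in $R$. It consists of the matrices that are diagonal in eigenbases of the $V_i$, and $\g^\gamma=\g\cap\dl_\gamma$. Let $A_\gamma$ be the identity component of the Zariski closure of the group generated by $\sigma(\gamma)$, and let $\al_\gamma\subset\g^\gamma$ be its Lie algebra. The torus $A_\gamma$ contains a power of $\sigma(\gamma)$. Hence it acts on each $V_i$ with distinct weights, and the commutant of $\al_\gamma$ in $R$ is again $\dl_\gamma$.

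Let $\lambda=(\lambda_1,...,\lambda_d)$ list the eigenvalues of $\sigma(\gamma)$ on $V$. Then $\al_\gamma\subset\dl_\gamma=\C^d$ is the annihilator of the {\it relation lattice}
$$\Lambda_\gamma(\sigma)=\{\nu\in\mathbb{Z}^d\ |\ \lambda^\nu=1\}.$$
Since $\al_\gamma$ is defined over $\mathbb{Q}$, the trace form is non-degenerate on it. Let $\pr_\gamma:\dl_\gamma\to\al_\gamma$ be the orthogonal projection.

\subsection{Balanced Representations}

\begin{definition}
A nonresonant $\sigma$ is balanced if, whenever two curves $\gamma,\gamma'$ cross exactly once and are based at the crossing,
\begin{equation}\label{balance}
\langle\pr_\gamma x,y\rangle=\langle x,\pr_{\gamma'}y\rangle\qquad\text{for all } x\in\dl_\gamma,\ y\in\dl_{\gamma'}.
\end{equation}
\end{definition}

\begin{lemma}\label{generic}
Let $N\subset\LL$ be a connected real analytic submanifold that contains, for each curve, a point nonresonant at that curve. A generic $\sigma\in N$ is nonresonant and has the following properties.
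\begin{enumerate}
\item For each curve $\gamma$ and all $\sigma'\in N$ near $\sigma$ we have $\Lambda_\gamma(\sigma)\subset\Lambda_\gamma(\sigma')$, with equality for generic $\sigma'$.
\item If the complex span of $T_\sigma N$ contains $\xi_\gamma(\al_\gamma)$ for every curve $\gamma$, then $\sigma$ is balanced.
\end{enumerate}
\end{lemma}

\begin{proof}
Nonresonance is the non-vanishing of countably many analytic functions, none of them identically zero on $N$. Fix $\gamma$. Cover the dense open set where its eigenvalues on each $V_i$ are distinct by countably many connected charts on which they are analytic. On such a chart, an equation $\lambda^\nu=1$ holds either identically or on a closed nowhere dense set. Discarding all these nowhere dense sets gives (1).

By (1), the derivative of $\log\lambda$ along any vector in the complex span of $T_\sigma N$ lies in $\al_\gamma$. Let $\gamma'$ cross $\gamma$ once, and let $t\in\al_{\gamma'}$. By (T2), the derivative along $\xi_{\gamma'}(t)$ is, up to sign, the orthogonal projection of $t$ to $\dl_\gamma$. Therefore $\langle x-\pr_\gamma x,t\rangle=0$ for $x\in\dl_\gamma$. The same holds with $\gamma$ and $\gamma'$ exchanged. So both sides of \eqref{balance} equal $\langle\pr_\gamma x,\pr_{\gamma'}y\rangle$.
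\end{proof}

\section{Invariant Subvarieties of a Leaf}\label{density}

Our goal is the following statement.

\begin{theorem}\label{main}
Let $\LL$ be a leaf, let $\Gamma\subset\Mod$ have finite index, and let $Z\subset\LL$ be an irreducible, Zariski closed, $\Gamma$-invariant subset. Suppose that for each curve some point of $Z$ is nonresonant at that curve. Then $Z=\LL$.
\end{theorem}

By {\it pants} we mean a three-holed sphere $Q$ in the interior of $\Sigma$ whose complement is connected. The closure $\Sigma_Q$ of the complement has genus $g-2$. The boundary circles of $Q$ are its {\it cuffs}, and a {\it seam} is a simple arc in $Q$ joining two different cuffs. Two cuffs are always based at a point of their seam. By the classification of surfaces, $\Mod$ acts transitively on isotopy classes of pants with ordered cuffs.

\begin{definition}
The pants $Q$ is full for $\sigma$ if, for every ordered pair $\alpha,\beta$ of different cuffs and every $i$, the products $\sigma(\beta)^l\sigma(\alpha)^j$, $j,l\in\mathbb{Z}$, span $\End(V_i)$.
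\end{definition}

This is a Zariski open condition on $\sigma$. The theorem rests on three propositions.

\begin{prop}\label{full}
Under the hypotheses of Theorem \ref{main}, all pants are full for generic $\sigma\in Z$.
\end{prop}

\begin{prop}\label{maximal}
For each curve $\alpha$ there is a finite set of pants with the following property. If $\sigma\in\R^s$ is nonresonant and balanced, and these pants are full for $\sigma$, then $\al_\alpha=\g^\alpha$.
\end{prop}

\begin{prop}\label{span}
If all pants are full for $\sigma\in\R^s$, then the spaces $\xi_\gamma(\g^\gamma)$, taken over all curves $\gamma$, span $\Hp$.
\end{prop}

We also record a consequence of invariance. Let $\sigma\in Z$ be nonresonant at $\gamma$. The set of $z\in A_\gamma$ for which $\sigma_z$ lies in the Zariski closure of $Z$ in $\R$ is Zariski closed. Some power of the Dehn twist about $\gamma$ lies in $\Gamma$, so by (T1) this set is Zariski dense in $A_\gamma$. Since $\R^s$ is open, we conclude that
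\begin{equation}\label{flow}
\sigma_z\in Z\quad\text{for all $z\in A_\gamma$ near the identity.}
\end{equation}

We deduce the theorem first, and prove the propositions in the next two sections.

\begin{proof}[Proof of Theorem \ref{main}]
Let $N$ be the smooth locus of $Z$, and let $\sigma\in N$ be generic. By \eqref{flow}, $T_\sigma Z$ contains $\xi_\gamma(\al_\gamma)$ for every curve $\gamma$. So $\sigma$ is balanced by Lemma \ref{generic}. Propositions \ref{full} and \ref{maximal} give $\al_\gamma=\g^\gamma$ for every curve. The space $T_\sigma Z$ also contains the coboundaries, so Proposition \ref{span} gives $T_\sigma Z=\Zp$. Thus $\dim Z=\dim\LL$, and $\LL$ is irreducible.
\end{proof}

The next corollary contains Theorem \ref{intro1}.

\begin{corollary}\label{orbit}
Let $\rho\in\R^s$ be nonresonant, and let $\Gamma\subset\Mod$ have finite index. Then the Zariski closure of the $\Gamma$-orbit of the conjugacy class of $\rho$ contains the leaf through $\rho$.
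\end{corollary}

\begin{proof}
Take the closure among the points of $\R^s$ with the boundary classes of $\rho$, and let $Z$ be an irreducible component containing $\rho$. It is preserved by the connected group $\G$ and by a finite index subgroup of $\Gamma$. Theorem \ref{main} applies to $Z$.
\end{proof}

\begin{commnt}
The hypothesis of Theorem \ref{main} depends only on the $\Gamma$-orbit of a curve, and these orbits are infinite. So Corollary \ref{orbit} remains true if $\rho$ is resonant at finitely many curves. If $Z$ is invariant under all of $\Mod$, then nonresonance of one point at one curve already forces $Z=\LL$.
\end{commnt}

\section{Eigenvectors on a Pair of Pants}\label{pants}

We now prove Proposition \ref{full}. Fix a summand $V_i$, and let all matrices act on it. For pants $Q$ with two chosen cuffs $\alpha,\beta$, let
$$c_\sigma(Q;\alpha,\beta)=\dim\mathrm{span}\{\sigma(\beta)^l\sigma(\alpha)^j\ |\ j,l\in\mathbb{Z}\}.$$
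Let $c(Q;\alpha,\beta)$ be the maximum of this number over $Z$. It is attained on a dense Zariski open set, and it is unchanged when $(Q;\alpha,\beta)$ is moved by $\Gamma$. We fix a nonresonant $\sigma\in Z$ at which all of these countably many maxima are attained. A generic point has this property.

For an eigenline $\ell$ of $\sigma(\alpha)$, let $W_\beta(\ell)$ be the smallest $\sigma(\beta)$-invariant subspace containing $\ell$. It is the sum of the eigenlines of $\sigma(\beta)$ along which $\ell$ has a non-zero component. The span above has a basis consisting of the non-zero products of an eigenprojection of $\sigma(\beta)$ with an eigenprojection of $\sigma(\alpha)$. Hence
\begin{equation}\label{count}
c_\sigma(Q;\alpha,\beta)=\sum_\ell\dim W_\beta(\ell).
\end{equation}
We must show that $W_\beta(\ell)$ is always $V_i$.

\begin{lemma}\label{hull}
Let $\alpha,\delta$ be two cuffs of $Q$, based at the endpoint $q\in\delta$ of their seam $e_1$. For each eigenline $\ell$ of $\sigma(\alpha)$, the space $W_\delta(\ell)$ is invariant under $\pi_1(\Sigma_Q,q)$.
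\end{lemma}

\begin{proof}
Let $\beta$ be a non-separating simple closed curve of $\Sigma_Q$, joined to $q$ by a simple arc $e_2\subset\Sigma_Q$ that meets $\beta$ only at its end. Since $\Sigma_Q$ has positive genus, the loops obtained in this way generate $\pi_1(\Sigma_Q,q)$. It is therefore enough to show that $W_\delta(\ell)=W_\beta(\ell)$.

The union $\alpha\cup\beta$ does not separate $\Sigma$. So $\alpha$ and $\beta$ are cuffs of pants $Q'$ with seam $e_1e_2$, and $\delta$ crosses this seam once, at $q$. In this situation we say that $(Q';\alpha,\beta)$ {\it extends} $(Q;\alpha,\delta)$.

Twist along $\delta$ by $z\in A_\delta$. Up to conjugation, and up to replacing $z$ by $z^{-1}$, this changes the pair $(\sigma(\alpha),\sigma(\beta))$ into $(z\sigma(\alpha)z^{-1},\sigma(\beta))$. So each eigenline $\ell$ is replaced by $z\ell$. For $z$ near the identity, the non-zero components of these lines along the eigenlines of $\sigma(\beta)$ remain non-zero. By \eqref{flow} and \eqref{count}, the total number of non-zero components cannot increase, because it is already maximal on $Z$. Hence $z\ell\subset W_\beta(\ell)$ for all $z$ near the identity. The weights of $A_\delta$ are distinct, so these lines $z\ell$ span $W_\delta(\ell)$. Thus
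\begin{equation}\label{grow}
W_\delta(\ell)\subset W_\beta(\ell),\qquad\text{and so}\qquad c(Q;\alpha,\delta)\leq c(Q';\alpha,\beta).
\end{equation}

Write $\mathbf{Q}=(Q;\alpha,\delta)$, and choose $\varphi\in\Mod$ with $\varphi\mathbf{Q}=(Q';\alpha,\beta)$. Then $\varphi^{j+1}\mathbf{Q}$ extends $\varphi^j\mathbf{Q}$ for every $j$. Choosing $r\geq1$ with $\varphi^r\in\Gamma$, we obtain
$$c(\mathbf{Q})\leq c(\varphi\mathbf{Q})\leq\cdots\leq c(\varphi^r\mathbf{Q})=c(\mathbf{Q}).$$
So the inequality in \eqref{grow} is an equality. By \eqref{count}, so is each inclusion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{full}]
In the notation of Lemma \ref{hull}, a subspace invariant under $\pi_1(Q,q)$ is a sum of eigenlines $\ell$ of $\sigma(\alpha)$, and hence a sum of spaces $W_\delta(\ell)$. So every $\pi_1(Q,q)$-invariant subspace is $\pi_1(\Sigma_Q,q)$-invariant. This holds for all pants.

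Now let $W=W_\delta(\ell)$. Since $\Sigma_Q$ has genus at least two, it contains pants $Q_2$ such that $\Sigma_0=\Sigma_Q\cap\Sigma_{Q_2}$ is connected. Move the base point within $\Sigma_0$ to a cuff of $Q_2$. By Lemma \ref{hull}, $W$ is invariant under $\pi_1(\Sigma_Q)$, which contains $\pi_1(Q_2)$. By the previous paragraph it is then invariant under $\pi_1(\Sigma_{Q_2})$. By van Kampen's theorem, $\pi_1(\Sigma_Q)$ and $\pi_1(\Sigma_{Q_2})$ generate $\pi$. Since $V_i$ is irreducible, $W=V_i$.
\end{proof}

\section{Frames and Flat Endomorphisms}\label{frames}

Propositions \ref{maximal} and \ref{span} both use two families of curves such that each family spans $\End(V_i)$, and each curve of one family crosses each curve of the other exactly once.

\subsection{Frames}

\begin{definition}
A frame $(Q,\alpha)$ consists of pants $Q$ and an oriented curve $\alpha$ that meets $Q$ in a seam. Two frames $(Q,\alpha)$ and $(Q',\beta)$ are dual at a point $p\notin Q\cup Q'$ if $Q\cup\alpha$ and $Q'\cup\beta$ meet only at $p$, where $\alpha$ and $\beta$ cross transversally.
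\end{definition}

Given a frame, we base loops on the arc $\iota=\alpha\cap\Sigma_Q$. This arc is contractible, so the choice of base point on it does not matter. Let $\CC(Q,\alpha)$ be the set of curves obtained from $\alpha$ by Dehn twists, supported in $Q$, about the two cuffs that $\alpha$ crosses. Let $\delta_1$ and $\delta_2$ be these cuffs in the order that $\alpha$ meets them, both joined to the base point by going forward along $\alpha$. Then
$$\CC(Q,\alpha)=\{\delta_1^j\delta_2^l\alpha\ |\ j,l\in\mathbb{Z}\}.$$
Suppose $Q$ is full for $\sigma$. Then the matrices $\sigma(\gamma)$, $\gamma\in\CC(Q,\alpha)$, span $\End(V_i)$ for each $i$. If $\sigma$ is also nonresonant, then the spaces $\dl_\gamma$ span $R$, because $\dl_\gamma$ contains the component of $\sigma(\gamma)$ in each $\End(V_i)$. If two frames are dual at $p$, every curve of the first family crosses every curve of the second exactly once, at $p$.

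\begin{lemma}\label{topology}
Let $(Q,\alpha)$ be a frame, and let $p$ be an interior point of $\iota$.
\begin{enumerate}
\item $\pi_1(\Sigma_Q)$ is generated by finitely many non-separating simple closed curves of $\Sigma_Q$, each crossing $\iota$ once and based at the crossing.
\item There is a frame $(Q',\beta)$, dual to $(Q,\alpha)$ at $p$, with $\Sigma_Q\cap\Sigma_{Q'}$ connected. In particular $\pi_1(\Sigma_Q,p)$ and $\pi_1(\Sigma_{Q'},p)$ generate $\pi$.
\item If $\delta$ is a curve as in (1) and $p\notin\delta$, then some frame dual to $(Q,\alpha)$ at $p$ is disjoint from $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a standard model for a compact connected surface of genus $h\geq1$ with an arc joining two different boundary circles. The surface is a disk with bands whose feet occur in the order
$$d\,d\ \ a_1b_1a_1b_1\ \cdots\ a_hb_ha_hb_h\ \ c_1c_1\ \cdots\ c_sc_s.$$
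The arc is the co-core of $d$, and the $c_j$ are parallel to the other boundary circles, in any prescribed order. Each letter also denotes the loop running through its band from the first foot to the second. A product of pairwise unlinked bands, taken from left to right, is represented by a simple closed curve.

(1) Apply the model to $(\Sigma_Q,\iota)$, where $h=g-2\geq2$. The curves $da_j$, $db_j$, $da_1a_2$ and $da_1c_j$ have the required properties.

(2) Let $\beta=da_1a_2$, drawn through $p$. The disjoint curves $b_1$ and $b_2$ each cross $\beta$ once. Let $Q'$ be a regular neighborhood of the union of $b_1$, $b_2$, and the arc of $\beta$ between them that misses $\iota$. Since $b_1\cup b_2$ does not separate $\Sigma_Q$, neither does $Q'$. The last assertion follows from van Kampen's theorem.

(3) Cut $\Sigma_Q$ along $\delta$, and then along the half of $\iota$ that does not contain $p$. The result $S$ is connected, of genus $h=g-3\geq1$. The other half $\iota'$ of $\iota$ joins two different boundary circles of $S$. The cuff of $Q$ missed by $\alpha$ is a third boundary circle. Apply the model to $(S,\iota')$, with $c_1$ parallel to this cuff.

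Let $\beta=da_h$, drawn through $p$. Join $b_h$ to $c_1$ by an arc in the disk that misses $\beta$, and let $Q'$ be a regular neighborhood of the union of $b_h$, $c_1$ and this arc. Then $Q'$ misses $\iota'$, and $\beta$ meets it in a seam. The complement of $Q'$ in $S$ has two components, one of them a collar of the third cuff. Both are attached to $Q$ in $\Sigma$. So $\Sigma-Q'$ is connected, and $(Q',\beta)$ is the required frame.
\end{proof}

We will also use the following observation.

\begin{lemma}\label{linear}
Let $(x_a)$ and $(y_b)$ be spanning families in a vector space with a non-degenerate symmetric form. Suppose $\langle x_a',y_b\rangle=\langle x_a,y_b'\rangle$ for all $a,b$. Then $x_a\mapsto x_a'$ and $y_b\mapsto y_b'$ extend to linear maps, which are adjoint to each other.
\end{lemma}

\begin{proof}
If $\sum s_ax_a=0$, then $\sum s_ax_a'$ is orthogonal to every $y_b$, and so it vanishes. The second map is handled in the same way.
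\end{proof}

\subsection{The Twist Tori are Maximal}

\begin{proof}[Proof of Proposition \ref{maximal}]
All curves are equivalent under $\Mod$, so $\alpha$ belongs to a frame $(Q,\alpha)$. Choose $(Q',\beta)$ as in Lemma \ref{topology}(2). For each of these two frames choose generators $\delta$ as in Lemma \ref{topology}(1). For each such $\delta$ choose two dual frames as in Lemma \ref{topology}(3), at points on either side of $\delta$. The pants of all these frames form our finite set.

Let $\CC=\CC(Q,\alpha)$ and $\CC'=\CC(Q',\beta)$. By \eqref{balance} and Lemma \ref{linear}, there are mutually adjoint linear maps $\theta,\theta':R\to R$ with
$$\theta|_{\dl_\gamma}=\pr_\gamma\quad(\gamma\in\CC),\qquad\theta'|_{\dl_{\gamma'}}=\pr_{\gamma'}\quad(\gamma'\in\CC').$$

We claim that $\theta$ commutes with $\Ad\,\sigma(\delta)$ for each chosen generator $\delta$ of $\pi_1(\Sigma_Q)$. Apply a Dehn twist about $\delta$, of the appropriate sign, to a curve $\gamma\in\CC$. Read from a point of $\iota$ before $\delta$, the new curve is the loop $\delta\gamma$. Read from a point after $\delta$, it is the loop $\gamma\delta$.

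The dual frame chosen before $\delta$ misses $\delta$. So each curve of its family crosses each member of $\CC\cup\delta\CC$ exactly once. By \eqref{balance} and Lemma \ref{linear}, a single linear map restricts to $\pr_\eta$ on $\dl_\eta$ for all $\eta\in\CC\cup\delta\CC$. This map is $\theta$, since the $\dl_\gamma$ with $\gamma\in\CC$ already span $R$. The dual frame chosen after $\delta$ gives the same conclusion for $\CC\cup\CC\delta$. Thus
$$\theta|_{\dl_{\delta\gamma}}=\pr_{\delta\gamma}\qquad\text{and}\qquad\theta|_{\dl_{\gamma\delta}}=\pr_{\gamma\delta}\qquad(\gamma\in\CC).$$
Since $\delta\gamma=\delta(\gamma\delta)\delta^{-1}$, the map $\Ad\,\sigma(\delta)$ carries $\dl_{\gamma\delta}$ to $\dl_{\delta\gamma}$ and intertwines the two projections. So it commutes with $\theta$ on each $\dl_{\gamma\delta}$. These spaces span $R$, because the matrices $\sigma(\gamma)\sigma(\delta)$ span each $\End(V_i)$. This proves the claim.

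So $\theta$ commutes with $\pi_1(\Sigma_Q)$, and likewise $\theta'$ commutes with $\pi_1(\Sigma_{Q'})$. The group $\pi$ acts on $R$ by isometries, so the adjoint $\theta$ of $\theta'$ commutes with $\pi_1(\Sigma_{Q'})$ as well. Hence $\theta$ commutes with all of $\pi$.

By its definition, $\theta$ is a projection onto $\mathfrak{e}=\sum_{\gamma\in\CC}\al_\gamma\subset\g$. So $\mathfrak{e}$ is $\pi$-invariant, and is therefore an ideal of $\g$. The complementary ideal commutes with $\al_\alpha\subset\mathfrak{e}$, so it lies in the commutative algebra $\dl_\alpha$. Being semisimple, it is zero. Thus $\theta$ is the identity on $\g$. For $t\in\g^\alpha\subset\dl_\alpha$ we get $t=\theta t=\pr_\alpha t\in\al_\alpha$.
\end{proof}

\subsection{The Twist Flows Span}

\begin{proof}[Proof of Proposition \ref{span}]
Let $u\in\Zp$ be $\omega$-orthogonal to every $\xi_\gamma(\g^\gamma)$. Since $\omega$ is non-degenerate on $\Hp$, it suffices to show that $u$ is a coboundary. Since $\g$ is a direct summand of $R$, this may be checked in each $\End(V_i)$. Fix $i$, and regard $\sigma(\gamma)$ and $\dot\sigma(\gamma)=u(\gamma)\sigma(\gamma)$ as elements of $\End(V_i)\subset R$.

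For a curve $\gamma$, the orthogonal projection of $\sigma(\gamma)$ to $\g$ lies in $\g^\gamma$. So (T3) gives $\tr\,\dot\sigma(\gamma)=0$. If $\gamma$ and $\gamma'$ cross once, at the base point, then $\gamma\gamma'$ is freely homotopic to a curve. Hence
$$\langle\dot\sigma(\gamma),\sigma(\gamma')\rangle=-\langle\sigma(\gamma),\dot\sigma(\gamma')\rangle.$$

We use the frames of the previous proof. Lemma \ref{linear} gives linear maps $D,D'$ of $\End(V_i)$, with $-D'$ adjoint to $D$, such that
$$D\sigma(\gamma)=\dot\sigma(\gamma)\quad(\gamma\in\CC),\qquad D'\sigma(\gamma')=\dot\sigma(\gamma')\quad(\gamma'\in\CC').$$
Let $\delta$ be one of the chosen generators of $\pi_1(\Sigma_Q)$. As before, the dual frame chosen before $\delta$ shows that $D\sigma(\delta\gamma)=\dot\sigma(\delta\gamma)$ for $\gamma\in\CC$. Since the $\sigma(\gamma)$ span, the identity
\begin{equation}\label{leibniz}
D(\sigma(w)x)=\dot\sigma(w)x+\sigma(w)Dx\qquad\text{for all }x\in\End(V_i)
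\end{equation}
holds for $w=\delta$. The elements $w$ satisfying \eqref{leibniz} form a subgroup, so it holds for all $w\in\pi_1(\Sigma_Q)$.

Next, $\langle D1,\sigma(\gamma')\rangle=-\tr\,\dot\sigma(\gamma')=0$ for all $\gamma'\in\CC'$, so $D1=0$. Taking $x=1$ in \eqref{leibniz} gives $D\sigma(w)=\dot\sigma(w)$ on $\pi_1(\Sigma_Q)$. By symmetry, $D'\sigma(w)=\dot\sigma(w)$ on $\pi_1(\Sigma_{Q'})$.

The surface $\Sigma_Q$ contains the full pants $Q'$, so the image of $\pi_1(\Sigma_Q)$ spans $\End(V_i)$. Then \eqref{leibniz} says that $D$ is a derivation of $\End(V_i)$. Hence $Dx=[y,x]$ for some matrix $y$. This map is skew-adjoint, so $D'=D$. Therefore $\dot\sigma(w)=[y,\sigma(w)]$ on two subgroups that generate $\pi$, and $u$ is a coboundary.
\end{proof}

Theorem \ref{main} is now proved.

\section{Unitary Representations}\label{unitary}

Here $\G=\SLm$, $V=\C^m$, and $K=\SU(m)$. We quote two results. In genus at least two, the space of classes of $K$-representations with prescribed boundary classes is connected \cite{AMM}. The group $\Mod$ acts on it ergodically, for the symplectic volume of the irreducible locus \cite{PX1,PX2}. So a closed invariant set containing a non-empty open subset of the irreducible locus contains that whole locus. We only need to find such an open subset.

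\begin{proof}[Proof of Theorem \ref{intro2}]
The image of $\rho$ is Zariski dense in $\G$. Let $\LL$ be its leaf. Let $Y\subset\mathrm{Hom}(\pi,K)$ be the closure, in the usual topology, of its orbit under $\Mod$ and $K$-conjugation.

Apply Propositions \ref{full} and \ref{span} at a generic point of $Z=\LL$. We obtain curves $\gamma_1,...,\gamma_r$ and a non-empty Zariski open set $U\subset\LL$, invariant under conjugation, on which the following hold. Each $\sigma(\gamma_j)$ has distinct eigenvalues. The spaces $\xi_{\gamma_j}(\g^{\gamma_j})$ span $\Hp$. The finitely many pants that Proposition \ref{maximal} assigns to the $\gamma_j$ are full.

Consider the connected real analytic submanifolds $N\subset Y\cap U$ that contain a nonresonant point. By Theorem \ref{intro1} the orbit of $\rho$ meets $U$, so there is one of dimension zero. Choose $N$ of the largest possible dimension, and let $\sigma\in N$ be generic, as in Lemma \ref{generic}.

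Let $\gamma$ be a curve and $t\in\al_\gamma\cap\mathfrak{su}(m)$. We claim that $\xi_\gamma(t)\in T_\sigma N$. For $\sigma'\in N$ near $\sigma$, let $t(\sigma')$ act on the eigenlines of $\sigma'(\gamma)$ by the same scalars by which $t$ acts on those of $\sigma(\gamma)$. For generic $\sigma'$ the relation lattices of $\sigma$ and $\sigma'$ agree. Kronecker's theorem then puts $\exp(s\,t(\sigma'))$, for all real $s$, in the closure of the group generated by $\sigma'(\gamma)$. By (T1), and since $Y$ is closed, the analytic map
$$(\sigma',s)\longmapsto\sigma'_{\exp(s\,t(\sigma'))}$$
takes values in $Y$. If $\xi_\gamma(t)$ were not tangent to $N$, this map would be an immersion at $(\sigma,0)$. It would then produce a submanifold of $Y\cap U$ through $\sigma$ of larger dimension than $N$. This proves the claim. The same argument, applied to conjugation, shows that $T_\sigma N$ contains the coboundaries with values in $\mathfrak{su}(m)$.

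The space $\al_\gamma$ is the complex span of $\al_\gamma\cap\mathfrak{su}(m)$. So $\sigma$ is balanced by Lemma \ref{generic}, and $\al_{\gamma_j}=\g^{\gamma_j}$ for all $j$ by Proposition \ref{maximal}. By the choice of $U$, the complex span of $T_\sigma N$ is all of $\Zp$. Hence $\dim_{\mathbb{R}}N\geq\dim_\C\LL$. The latter number is the real dimension of the manifold of irreducible $K$-representations with the given boundary classes. So $N$ is open in that manifold.
\end{proof}

\section{Poisson Subvarieties and Symmetries of Leaves}\label{apps}

In this section $\G$ is a special linear group or a product of such groups, with all $m,m_i\geq2$, and $\Gamma\subset\Mod$ has finite index. A nonresonant point of $\R^s$ for $\SLm$ has Zariski dense image, since the Lie algebra of the closure of its image is a non-zero ideal.

\subsection{Invariant Subvarieties}

\begin{corollary}
Let $Z$ be an irreducible closed $\Gamma$-invariant subvariety of the $\SLm$-character variety. If $Z$ contains one nonresonant representation with Zariski dense image, then $Z$ is a Poisson subvariety. If $\Sigma$ is closed, then $Z=\X$.
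\end{corollary}

\begin{proof}
A generic point of $Z$ is nonresonant and lies in $\R^s$. By Corollary \ref{orbit}, $Z$ contains the leaf through it. So every Hamiltonian vector field is tangent to $Z$ on a dense set, and the ideal of $Z$ is a Poisson ideal. For a closed surface $\R$ is irreducible \cite{RBC}, so there is a single leaf and it is dense.
\end{proof}

\subsection{Several Representations at Once}
Call $\rho$ and $\rho'$ {\it equivalent} if they have the same rank $m$ and $\rho'$ is conjugate to $\chi\otimes\rho$ or $\chi\otimes\rho^*$, where $\chi$ is a character of $\pi$ with $\chi^m=1$ and $\rho^*$ is the dual of $\rho$.

\begin{corollary}\label{tuples}
Let $\rho_i:\pi\to\mathrm{SL}(m_i,\C)$, $1\leq i\leq k$, be nonresonant, Zariski dense, and pairwise inequivalent. Then the Zariski closure of the diagonal $\Gamma$-orbit of $(\rho_1,...,\rho_k)$ contains the product of their leaves. If $\Sigma$ is closed and $1\neq w\in\pi$, then the points
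$$\big(\tr\,\rho_1(\varphi w),...,\tr\,\rho_k(\varphi w)\big),\qquad\varphi\in\Gamma,$$
are Zariski dense in $\C^k$.
\end{corollary}

\begin{proof}
The Lie algebra of the Zariski closure of the joint image projects onto each $\mathfrak{sl}(m_i,\C)$. If it were proper, Goursat's lemma would give a $\pi$-equivariant isomorphism between two of these Lie algebras. The automorphisms of $\mathfrak{sl}(m,\C)$ are generated by conjugations and the negative transpose, so two of the $\rho_i$ would be equivalent. Hence the joint image is Zariski dense in $\G=\prod\mathrm{SL}(m_i,\C)$, and Corollary \ref{orbit} applies with $V_i=\C^{m_i}$.

For closed $\Sigma$, each leaf is dense in its character variety. The trace of $w$ is not constant there, since it takes different values on the trivial representation and on the symmetric power of a Fuchsian one. This gives the second assertion.
\end{proof}

In particular, two Zariski dense Borel Anosov representations are equivalent as soon as their traces satisfy one non-trivial polynomial relation along the mapping class group orbit of one non-trivial loop.

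\subsection{Equivariant Maps}

\begin{lemma}\label{exist}
A generic point of any leaf $\LL$ for $\SLm$ is nonresonant.
\end{lemma}

\begin{proof}
For $h\geq2$, the product of $h$ commutators is a flat map $\G^{2h}\to\G$ (see \cite[Section 6]{GH} for $h=2$, which implies the rest). So its fibers have dimension $(2h-1)\dim\G$. A given curve is the first generator in some standard presentation of $\pi$. Evaluating on the first pair of generators gives a map $\LL\to\G^2$ whose fibers have dimension at most
$$(2g-3)\dim\G+\sum\dim C_j=\dim\LL-2\dim\G.$$
So this map is dominant, and a generic point is nonresonant at the given curve.
\end{proof}

\begin{corollary}\label{maps}
Let $\mathcal{F}$ be a leaf of the $\SLm$-character variety, preserved by $\Gamma$. Let $f$ be a $\Gamma$-equivariant rational map from $\mathcal{F}$ to the $\mathrm{SL}(m',\C)$-character variety. Suppose some value of $f$ is nonresonant and Zariski dense, as happens when $f$ dominates a leaf. Then $m'=m$, and there is a character $\chi$ such that $f$ is $\rho\mapsto\chi\otimes\rho$ or $\rho\mapsto\chi\otimes\rho^*$.
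\end{corollary}

\begin{proof}
Let $\rho\in\mathcal{F}$ be generic. Then $f$ is defined along its orbit, and by Lemma \ref{exist} and the hypothesis, both $\rho$ and $f(\rho)$ are nonresonant and Zariski dense. The orbit of $(\rho,f(\rho))$ lies in the graph of $f$, whose dimension is smaller than that of the product of the two leaves. By Corollary \ref{tuples}, $\rho$ and $f(\rho)$ are equivalent. There are only finitely many characters $\chi$ with $\chi^m=1$. So one of the stated formulas holds on a Zariski dense set, and hence identically.
\end{proof}

\begin{commnt}
In genus zero, Katz's middle convolution gives equivariant isomorphisms between leaves of different ranks (see \cite{Lit}). Corollary \ref{maps} shows that there is no such birational symmetry in genus at least four.
\end{commnt}

\begin{commnt}
We have not treated genus at most three, nor described the orbit closures of resonant representations. Nonresonance forces the weights of each $V_i$ to have multiplicity one, so Theorem \ref{main} says nothing about groups with a factor of type $F_4$ or $E_8$. It would be interesting to know whether nonresonance at a single curve suffices in Theorem \ref{intro1}.
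\end{commnt}

\end{document}
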